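\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}_4(\R)}
\newcommand{\PSL}{\mathrm{PSL}_4(\R)}
\newcommand{\PGL}{\mathrm{PGL}_4(\R)}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\hO}{\widehat{\Omega}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Non-convex Projective Structures on Closed Hyperbolic 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
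We construct closed hyperbolic $3$-manifolds, in infinitely many commensurability classes, that are quotients of domains in $\RP^3$ by free groups. The resulting projective structures are not convex, which answers a question of Cooper. We deduce that every finitely generated dense subgroup of $\PSL$ is the holonomy group of a projective structure on a closed hyperbolic $3$-manifold.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed orientable hyperbolic $3$-manifold. By Mostow rigidity $M$ carries only one hyperbolic structure. The Klein model turns this structure into a point of the space $\RP(M)$ of marked real projective structures on $M$, and this space can be larger than a point. Its best understood part is the set $\B(M)$ of \emph{properly convex} structures, which present $M$ as a quotient of a bounded convex domain in an affine patch.

Theorems of Koszul \cite{Koszul} and Benoist \cite{Benoist} say that the holonomies of the points of $\B(M)$ fill out whole components of the representation variety. Consequently no deformation of the hyperbolic structure can destroy convexity, whether it comes from bending \cite{JM} or is one of those found by Cooper, Long, and Thistlethwaite \cite{CLT}. For cusped manifolds a deformation can destroy convexity, and Ballas \cite{Ballas} showed for the figure-eight knot how to retain it by controlling the cusp. Control of the cusps later gave convex structures on closed toroidal manifolds \cite{BDL}. Ballas, Danciger, Lee, and Marquis have also announced convex structures on hyperbolic Dehn fillings that are not deformations of the hyperbolic structure.

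All of these constructions stay within convex geometry. It is natural to wonder whether, for a closed hyperbolic $3$-manifold, there is anything outside it. The question was posed by Cooper and is recorded in the problem list \cite{DHM}: \emph{must every projective structure on a closed hyperbolic $3$-manifold be convex?}

For closed hyperbolic surfaces the answer is no. One can cut along a closed geodesic and insert an annulus that wraps around the projective plane \cite{ST,GoldmanF,CG}. The direct analogue of this operation in dimension three takes place along an essential torus, and so is unavailable in a hyperbolic manifold. Our main theorem shows that the answer is nevertheless no in dimension three as well.

\begin{theorem}\label{t:main}
There are infinitely many pairwise incommensurable closed orientable hyperbolic $3$-manifolds of the form $M=\Omega/\Gamma$, where $\Gamma\subset\SL$ is a finitely generated non-abelian free group and $\Omega\subset\RP^3$ is the complement of a Cantor set of pairwise disjoint lines. The resulting projective structures are not convex.
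\end{theorem}

\begin{remark}\label{r:explicit}
One example is as follows. Let $R$ be the linear map with $e_1\mapsto e_2\mapsto e_3\mapsto e_4\mapsto -e_1$. For large $T$, let $g$ be the linear involution that exchanges $-e_3$ with $T^5e_1$ and exchanges $e_2+2e_3+e_4$ with $Te_2$. Then the three elements $gR^sgR^{-s}$, $s=1,2,3$, freely generate a group $\Gamma$ as in Theorem \ref{t:main}. The generators can be perturbed independently, so this structure lies in a $30$-parameter family.
\end{remark}

In the language of deformation spaces we obtain the following.

\begin{corollary}\label{c:space}
For $M$ as in Theorem \ref{t:main} we have $\RP(M)\neq\B(M)$, and $\RP(M)$ has a connected component containing no properly convex structure.
\end{corollary}

The holonomy groups in Theorem \ref{t:main} are discrete. After passing to finite covers we can deform the structures and lose this property too.

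\begin{theorem}\label{t:dense}
Let $M$ be as in Theorem \ref{t:main} and let $d\geq 2$. There is a finite cover $M_d$ of $M$ such that every dense subgroup of $\PSL$ generated by $d$ elements is the holonomy group of a projective structure on $M_d$. The developing map of such a structure is onto $\RP^3$ and is not a covering map.
\end{theorem}

Theorem \ref{t:dense} may be compared with the theorem of Gallo, Kapovich, and Marden \cite{GKM} on holonomies of complex projective structures on surfaces, although here only the image of the holonomy is prescribed.

Groups acting on the complement of a Cantor set of lines go back to the Schottky groups of Nori \cite{Nori} and of Seade and Verjovsky \cite{SV}. The general framework is the theory of domains of discontinuity for Anosov representations, due to Guichard and Wienhard \cite{GW} and to Kapovich, Leeb, and Porti \cite{KLP1}, and it gives us compactness of $\Omega/\Gamma$. The difficulty is to make the quotient hyperbolic. A Schottky group plays ping-pong on disjoint tubular neighborhoods of lines, and the boundaries of these tubes become essential tori in the quotient.

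We get around this in two steps. First we show that an essential torus in $\Omega/\Gamma$ forces a very special pattern on the linking numbers of the limit lines. Then we construct groups in which thin bundles of limit lines pass through one another at every scale, so that this pattern never occurs. The limit sets are reminiscent of the wild Cantor sets of conformal geometry considered by Bestvina and Cooper \cite{BC}. The fibration by hemispheres in Lemma \ref{l:notorus} is the one used by Walsh \cite{Walsh} for finite great circle links, and our verification of the Anosov property uses the method of invariant multicones \cite{ABY,BPS}.

We know of no earlier non-convex projective structure on a closed hyperbolic $3$-manifold. Our method does not prescribe the manifold, and it leaves open whether every closed hyperbolic $3$-manifold has a finite cover with such a structure.

The paper is organized as follows. Section \ref{s:background} collects background on projective structures, lines, and Anosov groups. Section \ref{s:tori} proves the criterion for hyperbolicity. In Section \ref{s:polygons} we build groups satisfying the criterion out of polygons in $\RP^3$. Section \ref{s:deform} deals with dense holonomy. In Section \ref{s:examples} we exhibit the polygons and prove the results stated above.

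\section{Background}\label{s:background}

\subsection{Projective Manifolds}

A \emph{projective structure} on a $3$-manifold $M$ is a maximal atlas with values in $\RP^3$ whose transition maps are locally in $\PGL$. It determines a local diffeomorphism $D:\widetilde M\to\RP^3$, the \emph{developing map}, which is equivariant for a homomorphism $h:\pi_1(M)\to\PGL$, the \emph{holonomy}. The image of $h$ is the \emph{holonomy group}. The structure is \emph{convex} if $D$ is a diffeomorphism onto a convex subset of an affine patch. In that case $h$ is injective.

We will use the following form of the Ehresmann--Thurston principle (see \cite{GoldmanG}).

\begin{theorem}\label{t:ET}
If $M$ is closed then the holonomies of projective structures on $M$ form an open subset of $\mathrm{Hom}(\pi_1(M),\PGL)$.
\end{theorem}

\subsection{Lines and Linking Numbers}

Let $E=\Lambda^2\R^4$. The formula $\omega\wedge\omega'=\pair{\omega}{\omega'}\,e_1\wedge e_2\wedge e_3\wedge e_4$ defines an $\SL$-invariant symmetric form on $E$. The line in $\RP^3$ through $[v]$ and $[w]$ is represented by $v\wedge w$, and in this way we regard lines as points of the projective space $\mathbb P(E)$. Lines represented by $\omega$ and $\omega'$ are disjoint exactly when $\pair{\omega}{\omega'}\neq0$.

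A line lifts to a great circle in $S^3$, and a representative $\omega$ orients this circle. With a suitable orientation of $S^3$, two disjoint oriented great circles have linking number $\sign\pair{\omega}{\omega'}$. If each of the lines $a,a'$ is disjoint from each of the lines $b,b'$ then we define
\begin{equation}\label{e:chi}
\chi(a,a';b,b')=\lk(a,b)\lk(a',b)\lk(a,b')\lk(a',b')\in\{\pm1\}.
\end{equation}
Each line occurs twice on the right, so $\chi$ does not depend on orientations. It is $\SL$-invariant, and $\chi(a,a';b,b')=\chi(b,b';a,a')$.

\subsection{Anosov Groups}

Write $\sigma_1\geq\sigma_2\geq\cdots$ for the singular values of a matrix. Let $G$ be a finitely generated group with word length $|\cdot|$. In this paper a representation $\rho:G\to\SL$ is called \emph{Anosov} if there are $C>0$ and $\kappa\in(0,1)$ such that
\begin{equation}\label{e:gap}
\frac{\sigma_3(\rho(\gamma))}{\sigma_2(\rho(\gamma))}\leq C\kappa^{|\gamma|}\qquad\text{for all }\gamma\in G.
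\end{equation}
By \cite{KLP2,BPS} this is equivalent to being Anosov in the usual sense with respect to the stabilizer of a $2$-plane. The next theorem combines this equivalence with the results of \cite{GW,KLP1} on limit maps and domains of discontinuity.

\begin{theorem}\label{t:anosov}
If $\rho:G\to\SL$ is Anosov then $G$ is word hyperbolic and $\rho$ has finite kernel. There is a continuous equivariant map $\xi$ from $\partial G$ to the space of lines in $\RP^3$ with the following properties.
\begin{enumerate}
\item If $a\neq b$ then $\xi(a)$ and $\xi(b)$ are disjoint.
\item Let $\gamma$ have infinite order, with attracting and repelling points $\gamma^\pm\in\partial G$. Then the eigenvalues of $\rho(\gamma)$ on the $2$-plane $\xi(\gamma^+)$ have strictly larger modulus than those on $\xi(\gamma^-)$.
\item $G$ acts properly discontinuously and cocompactly on
$$\Omega=\RP^3\smallsetminus\bigcup_{a\in\partial G}\xi(a).$$
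\end{enumerate}
\end{theorem}

We call the lines $\xi(a)$ \emph{limit lines} and their lifts to $S^3$ \emph{limit circles}, and we usually write $a$ for $\xi(a)$. The preimage of $\Omega$ in $S^3$ is denoted $\hO$.

\section{Obstructions to Tori Coming From Linking}\label{s:tori}

Throughout this section $\Gamma\subset\SL$ is a free group of finite rank at least $2$ whose inclusion is Anosov. Then $\partial\Gamma$ is a Cantor set, and the union of the limit circles is a circle bundle over it. This union has topological dimension one, so $\hO$ is non-empty and connected. Since $\Gamma$ is torsion-free, $M=\Omega/\Gamma$ is a closed connected orientable projective manifold. The map $\hO\to M$ is a regular covering with deck group $\Gamma\times\{\pm I\}$, and the holonomy is a surjection $h:\pi_1(M)\to\Gamma$.

We say that $\Gamma$ is \emph{interlaced} if the following two conditions hold.
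\begin{itemize}
\item[(I1)] Whenever $\partial\Gamma$ is the disjoint union of non-empty open sets $A$ and $B$, there are $a,a'\in A$ and $b,b'\in B$ with $\chi(a,a';b,b')=-1$.
\item[(I2)] For any distinct $b,b'\in\partial\Gamma$ there are $a,a'\in\partial\Gamma\smallsetminus\{b,b'\}$ with $\chi(a,a';b,b')=-1$.
\end{itemize}
The goal of this section is to show that these conditions make $M$ hyperbolic. We begin with spheres, for which neither condition is needed.

\begin{lemma}\label{l:irreducible}
$M$ is irreducible.
\end{lemma}

\begin{proof}
A smoothly embedded sphere in $\hO$ cuts $S^3$ into two balls. Any two limit circles have non-zero linking number, so all of them lie in the same ball, and the other ball is contained in $\hO$. Thus $\hO$ is irreducible, and so is every manifold that it covers.
\end{proof}

The next two lemmas deal with tori whose holonomy is trivial and infinite cyclic, respectively.

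\begin{lemma}\label{l:notorus}
If $\Gamma$ satisfies {\rm(I1)} then $\hO$ contains no embedded $\pi_1$-injective torus.
\end{lemma}

\begin{proof}
Suppose that $F$ is such a torus. It cuts $S^3$ into compact manifolds $W$ and $W'$, each with first homology $\Z$. Each limit circle lies in one of them, and this partitions $\partial\Gamma$ into open sets $A$ and $B$. Linking number is a bilinear pairing $H_1(W)\times H_1(W')\to\Z$. So, after orienting the circles, there are integer valued functions $w,w'$ with $\lk(a,b)=w(a)w'(b)$ for $a\in A$ and $b\in B$. The product \eqref{e:chi} is then a square whenever $a,a'\in A$ and $b,b'\in B$. By (I1) one of the two sets is empty, and we may assume that $W\subset\hO$.

It follows that $F$ is $\pi_1$-injective in $W$. A torus in $S^3$ bounds a solid torus on at least one side, so $W'$ is a solid torus. We claim that each limit circle $b$ is null-homologous in $W'$. If it is not, then $H_1(F)\to H_1(W'\smallsetminus b)$ is injective, because the longitude survives in $H_1(W')$ and the meridian has non-zero linking number with $b$. Then $F$ is $\pi_1$-injective on both of its sides in $S^3\smallsetminus b$, and hence in $S^3\smallsetminus b$. This is impossible since $\pi_1(S^3\smallsetminus b)=\Z$, and the claim follows. Therefore
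\begin{equation}\label{e:unlinked}
\lk(c,b)=0\quad\text{for every loop $c$ in $F$ and every limit circle $b$.}
\end{equation}

Fix a limit circle $b_0$, spanning a plane $P\subset\R^4$. Projection to $\R^4/P$ gives a fibration $\theta:S^3\smallsetminus b_0\to S^1$ whose fibers are the open hemispheres bounded by $b_0$. The plane of any other limit circle projects isomorphically to $\R^4/P$. Such a circle therefore meets each fiber transversely in exactly one point.

By \eqref{e:unlinked} the map $\theta|_F$ lifts to a real valued function. After a small isotopy of $F$ this is a Morse function with distinct critical values. Some component $c$ of a regular level set is essential in $F$. Indeed, finitely many such components cut $F$ into planar pieces, and if all of them bounded disks in $F$ we would have $H_1(F)=0$. The curve $c$ lies in a fiber of $\theta$ and bounds a disk there. A limit circle meeting this disk would have linking number $\pm1$ with $c$. By \eqref{e:unlinked} the disk is contained in $\hO$, which contradicts the $\pi_1$-injectivity of $F$.
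\end{proof}

\begin{lemma}\label{l:noannulus}
Suppose that $\Gamma$ satisfies {\rm(I2)}, and let $\gamma$ be the square of a non-trivial element of $\Gamma$. Then $\hO/\langle\gamma\rangle$ contains no embedded $\pi_1$-injective torus whose fundamental group maps non-trivially to $\langle\gamma\rangle$.
\end{lemma}

\begin{proof}
Let $Y$ be the complement in $S^3$ of the two limit circles $\gamma^\pm$. Then $Y\cong T^2\times\R$, and the linking numbers with $\gamma^+$ and $\gamma^-$ identify $\pi_1(Y)$ with $\Z^2$. By Theorem \ref{t:anosov}(2) the group $\langle\gamma\rangle$ acts freely and properly on $Y$. As $\gamma$ is a square it preserves the orientations of both circles, and so it acts trivially on $\pi_1(Y)$.

Thus $X=Y/\langle\gamma\rangle$ is an orientable manifold covered by $\R^3$ with $\pi_1(X)=\Z^2\times\Z$, where the last coordinate is the map to $\langle\gamma\rangle$. In particular $X$ is irreducible, and it is closed because it is homotopy equivalent to the $3$-torus. The complement of $\hO/\langle\gamma\rangle$ in $X$ is the union of the images of the limit circles $a\neq\gamma^\pm$. The image of $a$ is a loop in the class
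$$[a]=\big(\lk(a,\gamma^+),\lk(a,\gamma^-),0\big)=(\pm1,\pm1,0).$$

Suppose that $F$ is a torus as in the statement, and let $u,v\in\Z^3$ be the images of a basis of $\pi_1(F)$. At least one of them has non-zero last coordinate.

Assume first that $u$ and $v$ are independent. The algebraic intersection number of $F$ with $[a]$ is $\pm\det(u,v,[a])$, and it vanishes because $F$ misses the image of $a$. So all the classes $[a]$ lie in the line where the span of $u$ and $v$ meets $\R^2\times\{0\}$. This says that $\lk(a,\gamma^+)\lk(a,\gamma^-)$ does not depend on $a$. Hence $\chi(a,a';\gamma^+,\gamma^-)=1$ for all $a,a'$, contrary to (I2).

Assume next that $u$ and $v$ are dependent. Then $F$ is compressible in the irreducible manifold $X$, so it either lies in a ball or bounds a solid torus. It does not lie in a ball, since $u$ and $v$ are not both zero. The core of the solid torus has non-zero last coordinate, so no class $[a]$ is a multiple of the core. The solid torus therefore contains the image of no limit circle, and so it lies in $\hO/\langle\gamma\rangle$. This contradicts the $\pi_1$-injectivity of $F$.
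\end{proof}

Together the three lemmas give the criterion.

\begin{proposition}\label{p:hyperbolic}
If $\Gamma$ is interlaced then $M=\Omega/\Gamma$ admits a hyperbolic structure.
\end{proposition}

\begin{proof}
Suppose that $F\subset M$ is an embedded incompressible torus. Since $\Gamma$ is free, $h(\pi_1(F))$ is trivial or infinite cyclic. If it is trivial then a component of the preimage of $F$ in $\hO$ is compact, contradicting Lemma \ref{l:notorus}. Otherwise let $\gamma$ be the square of a generator. The image of $\pi_1(F)$ in $\Gamma\times\{\pm I\}$ contains $\langle\gamma\rangle$ with finite index. So the preimage of $F$ in $\hO/\langle\gamma\rangle$ has a compact component whose fundamental group maps onto $\langle\gamma\rangle$, contradicting Lemma \ref{l:noannulus}.

Thus $M$ is closed, orientable, and irreducible, and it contains no incompressible torus. It has $b_1(M)\geq2$ because $h$ is onto, so it is Haken. It is not Seifert fibered, since a closed orientable Seifert manifold with no incompressible torus has $b_1\leq1$. Thurston's hyperbolization theorem for Haken manifolds \cite{Thurston} now shows that $M$ is hyperbolic.
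\end{proof}

\section{Interlaced Groups Coming From Polygons}\label{s:polygons}

In this section we construct interlaced groups. To each side of a polygon we attach an involution that squeezes most lines into a thin bundle around that side. The bundle is much thinner at the initial vertex of the side than it is elsewhere, and this allows it to pass through the middle of the bundle around the previous side.

\subsection{Admissible Polygons}

Let $k\geq4$. For $s\in\Z/k$ let $p_s,q_s$ be points of $\RP^3$ such that $p_s,p_{s+1},q_s$ are not collinear. For each $s$ choose a basis $v^s_1,\dots,v^s_4$ of $\R^4$ of determinant one whose first three vectors represent $p_s,p_{s+1},q_s$, and put
$$\ell_s=v^s_1\wedge v^s_2,\qquad m_s=v^s_1\wedge v^s_3.$$
The lines $\ell_s$ are the sides of a polygon, and $m_s$ is a third line through the vertex $p_s$. We call the polygon \emph{admissible} if the following two conditions hold.
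\begin{itemize}
\item[(P1)] Two of the $2k$ lines $\ell_u,m_u$ meet only if they belong to one of the triples $\{\ell_{s-1},\ell_s,m_s\}$.
\item[(P2)] For each $s$ the ratio $\tau_s(\nu)=\pair{m_s}{\nu}/\pair{\ell_s}{\nu}$ takes both signs as $\nu$ ranges over those lines $\ell_u,m_u$ that are disjoint from $\ell_s$.
\end{itemize}
These conditions do not depend on the choice of bases. Fix an admissible polygon. By (P1) none of the ratios $\tau_s(\nu)$ is zero, so we can fix $K$ with $1/K<|\tau_s(\nu)|<K$ for all of them.

Let $T>1$ and $\eps=T^{-2}$. Define $g_s\in\SL$ to be the involution that exchanges $v^s_4$ with $T^5v^s_1$ and exchanges $v^s_3$ with $Tv^s_2$. Below, $O(\cdot)$ and $o(\cdot)$ refer to the limit $\eps\to0$, with constants depending only on the bases and on $K$.

The map $g_s$ sends $v_3^s\wedge v_4^s$ to $-T^6\ell_s$ and $v_2^s\wedge v_4^s$ to $-T^4m_s$. The images of the other four bivectors $v_i^s\wedge v_j^s$ stay bounded. The coefficients of $v_3^s\wedge v_4^s$ and $v_2^s\wedge v_4^s$ in $\omega\in E$ are $\pair{\ell_s}{\omega}$ and $-\pair{m_s}{\omega}$. Hence
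\begin{equation}\label{e:action}
-\eps^3g_s\omega=\pair{\ell_s}{\omega}\,\ell_s-\eps\pair{m_s}{\omega}\,m_s+O(\eps^3|\omega|).
\end{equation}

\subsection{Invariant Boxes}

Let $E_s\subset E$ be a complement to the span of $\ell_s$ and $m_s$. We define three open properly convex subsets of $\mathbb P(E)$, the \emph{boxes of index $s$}:
\begin{align*}
A_s^\pm&=\big\{[\ell_s+c\,\eps\, m_s+r]\ :\ 1/K<\pm c<K,\ r\in E_s,\ |r|<\eps^{3/2}\big\},\\
B_s&=\big\{[m_s+c\,\ell_s+r]\ :\ |c|<\eps^{1/4},\ r\in E_s,\ |r|<\eps^{3/2}\big\}.
\end{align*}
We say that $A_s^\pm$ is \emph{based at} $\ell_s$ and that $B_s$ is \emph{based at} $m_s$. A point in the closure of a box will always be represented by a vector of the displayed form.

\begin{lemma}\label{l:boxes}
The following holds for all sufficiently small $\eps$. Let $D$ be a box of index $u\neq s$ based at $\nu$.
\begin{enumerate}
\item If $u=s+1$ then $g_s\overline D\subset B_s$. Otherwise $g_s\overline D$ is contained in one of $A_s^\pm$. When $\nu$ is disjoint from $\ell_s$, the sign is that of $-\tau_s(\nu)$.
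\item Let $[\alpha]\in A_s^+$, $[\alpha']\in A_s^-$, and $[\omega]\in\overline D$. Then $\pair{\alpha}{\omega}\pair{\alpha'}{\omega}$ is negative if $u=s+1$ and positive otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
For $[\omega]\in\overline D$ put $x=\pair{\ell_s}{\omega}$ and $y=\pair{m_s}{\omega}$. By (P1) exactly one of the following three cases occurs.

\emph{Case (a): $\nu$ is disjoint from $\ell_s$.} Since $\omega=\nu+o(1)$, the number $x$ is bounded away from zero and $y/x=\tau_s(\nu)+o(1)$.

\emph{Case (b): $\nu=\ell_{s-1}$.} Here $\omega=\ell_{s-1}+c\eps m_{s-1}+O(\eps^{3/2})$ with $1/K\leq|c|\leq K$. The line $\ell_{s-1}$ meets both $\ell_s$ and $m_s$, so
$$x=c\eps\pair{\ell_s}{m_{s-1}}+O(\eps^{3/2}),\qquad y=c\eps\pair{m_s}{m_{s-1}}+O(\eps^{3/2}).$$
As $m_{s-1}$ is disjoint from $\ell_s$, we get $1/x=O(\eps^{-1})$ and $y/x=\tau_s(m_{s-1})+o(1)$.

\emph{Case (c): $u=s+1$.} Both $\ell_{s+1}$ and $m_{s+1}$ meet $\ell_s$, and neither meets $m_s$. So $x=O(\eps^{3/2})$, while $y=\pair{m_s}{\nu}+o(1)$ is bounded away from zero.

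In cases (a) and (b), dividing \eqref{e:action} by $x$ gives
$$g_s[\omega]=\big[\ell_s-(y/x)\,\eps\,m_s+O(\eps^2)\big].$$
In case (c), dividing by $-\eps y$ gives
$$g_s[\omega]=\big[m_s+O(\eps^{1/2})\,\ell_s+O(\eps^2)\big].$$
This proves (1).

For (2), let $\beta=\ell_s+c'\eps m_s+r$ represent a point of $A_s^\pm$. Then
$$\pair{\beta}{\omega}=x+c'\eps y+O(\eps^{3/2}).$$
In cases (a) and (b) this equals $x(1+o(1))$, whose sign does not depend on $c'$. In case (c) it equals $c'\eps y(1+o(1))$, whose sign changes with that of $c'$.
\end{proof}

From now on $\eps$ is fixed so that Lemma \ref{l:boxes} holds. Let $G$ be the free product of $k$ groups of order two, indexed by $\Z/k$, and let $\rho:G\to\SL$ send the $s$th generator to $g_s$. A word $s_1s_2\cdots$ in the indices is \emph{reduced} if $s_i\neq s_{i+1}$ for all $i$. The boundary $\partial G$ is the set of infinite reduced words. For a finite reduced word $w$, the \emph{cylinder} $C_w\subset\partial G$ consists of the words that begin with $w$.

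\begin{lemma}\label{l:isanosov}
The representation $\rho$ is Anosov and faithful. Each limit line in $C_s$ lies in the closure of a box of index $s$.
\end{lemma}

\begin{proof}
Give each box its Hilbert metric. A projective map that sends the closure of one box into another is a strict contraction, and its image has finite diameter \cite{Birkhoff}. Lemma \ref{l:boxes}(1) involves finitely many such maps, so they have a common contraction factor $\kappa<1$.

Let $\gamma=g_{s_1}\cdots g_{s_n}$ for a reduced word, and let $D$ be a box of index different from $s_n$. Then $\gamma D$ lies in a box, where it has Hilbert diameter at most $C_1\kappa^n$. Its diameter in the angle metric on $\mathbb P(E)$ is therefore at most $C_2\kappa^n$. Here and below the constants do not depend on $\gamma$.

Let $L$ be the linear map that $\gamma$ induces on $E$. For each box fix a basis of $E$ consisting of unit vectors that represent points of the box, and let $w_1,\dots,w_6$ be the basis for $D$. Then $|Lw_i\wedge Lw_j|\leq C_2\kappa^n\sigma_1(L)^2$. The $w_i\wedge w_j$ with $i<j$ form a basis of $\Lambda^2E$, so
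$$\sigma_1(L)\sigma_2(L)=\|\Lambda^2L\|\leq C_3\kappa^n\sigma_1(L)^2.$$
Since $\sigma_1(L)=\sigma_1(\gamma)\sigma_2(\gamma)$ and $\sigma_2(L)=\sigma_1(\gamma)\sigma_3(\gamma)$, this is \eqref{e:gap}. The group $G$ has no non-trivial finite normal subgroup, so $\rho$ is faithful.

Now suppose that $s_n\neq s_1$, and let $U$ be the union of the boxes of index $s_1$. Then $\gamma U\subset U$. By Theorem \ref{t:anosov}(2) the iterates under $\gamma$ of any point of $\mathbb P(E)$ outside a certain hyperplane converge to $\xi(\gamma^+)$. As $U$ is open, $\xi(\gamma^+)\in\overline U$. The points $\gamma^+$ obtained in this way are dense in $C_{s_1}$, and $\xi$ is continuous, which gives the last assertion.
\end{proof}

\subsection{The Linking Pattern}

We identify $G$ with its image. Let $\Gamma\subset G$ be the subgroup of words of even length. It is free of rank $k-1$, it is Anosov, and it has the same boundary and the same limit lines as $G$.

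\begin{lemma}\label{l:pattern}
For each $s$ there are $a_s,a_s'\in C_s$ such that $\chi(a_s,a_s';b,b')=-1$ for all $b\in C_{s+1}$ and all $b'\notin C_s\cup C_{s+1}$.
\end{lemma}

\begin{proof}
For every $u$, Lemmas \ref{l:boxes}(1) and \ref{l:isanosov} show that the limit lines in $g_uC_{u+1}\subset C_u$ lie in $B_u$, and that those in $g_uC_{u-1}\subset C_u$ lie in $A_u^+\cup A_u^-$. So for $\nu=\ell_u$ and for $\nu=m_u$, some limit line in $C_u$ lies in a box based at $\nu$.

By (P2) we can choose $\nu$ disjoint from $\ell_s$ with $\tau_s(\nu)$ of either sign. Applying $g_s$ to the corresponding limit lines gives $a_s,a_s'\in C_s$ with $a_s\in A_s^+$ and $a_s'\in A_s^-$. The conclusion now follows from Lemma \ref{l:boxes}(2).
\end{proof}

\begin{proposition}\label{p:interlaced}
$\Gamma$ is interlaced.
\end{proposition}

\begin{proof}
Since $\chi$ is $G$-invariant, we may translate by elements of $G$ when checking either condition.

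For (I2), cancel the common initial segment of $b$ and $b'$. Then $b\in C_u$ and $b'\in C_v$ with $u\neq v$. We cannot have both $v=u-1$ and $u=v-1$, so after exchanging $b$ and $b'$ we may assume that $v\neq u-1$. Lemma \ref{l:pattern} with $s=u-1$ provides $a$ and $a'$.

For (I1), think of the two open sets as a coloring of $\partial G$ with two colors. By compactness $C_w$ is monochromatic for all sufficiently long $w$. Take a longest word $w$, possibly empty, for which $C_w$ is not monochromatic, and translate the coloring by $w^{-1}$. There is now an index $j$ such that the cylinders $C_u$ with $u\neq j$ are monochromatic and both colors occur among them. Indeed, if $w$ is non-empty we take $j$ to be its last letter. If $w$ is empty we pick two cylinders $C_u$ of different colors and take $j$ to be any third index.

Choose a point $b_u\in C_u$ for every $u$, and give the index $u$ the color of $b_u$. We claim that there are $s\neq j$ and $u\notin\{s,s+1\}$ such that $s+1$ and $u$ both have the color opposite to that of $s$. If some color occurs at only one index, let $s$ be that index. It differs from $j$, and any $u\notin\{s,s+1\}$ will do. Otherwise each color occurs at least twice. The color changes at least twice as we go around $\Z/k$, so we can choose $s\neq j$ with $s$ and $s+1$ of different colors. We then let $u$ be a second index with the color of $s+1$. This proves the claim.

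Since $s\neq j$, the points $a_s$ and $a_s'$ both have the color of $s$, while $b_{s+1}$ and $b_u$ have the other color. By Lemma \ref{l:pattern}, $\chi(a_s,a_s';b_{s+1},b_u)=-1$.
\end{proof}

\section{Deforming the Holonomy}\label{s:deform}

In this section $M$ is a closed orientable hyperbolic $3$-manifold with a projective structure whose holonomy $h$ maps $\pi=\pi_1(M)$ onto a non-abelian free group $\Gamma\subset\PSL$. We first show that on a finite cover the holonomy factors through a free group with many spare generators.

\begin{lemma}\label{l:spare}
For every $n$ there are a finite index subgroup $\pi'\subset\pi$ and a finitely generated free group $F'$ such that $h|_{\pi'}$ is the composition of a surjection $\pi'\to F'$ with a homomorphism $F'\to\Gamma$ that kills $n$ elements of a basis of $F'$.
\end{lemma}

\begin{proof}
Choose a map from $M$ to a wedge of circles that induces $h$ and is transverse to the midpoints of the circles. The preimage of the midpoints is a closed two-sided surface. Its preimage in $\widetilde M$ is dual to a tree $\mathcal T$, on which $\pi$ acts without inversions and with finite quotient. The vertex and edge stabilizers are finitely generated and are contained in $\ker h$.

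We claim that some $\beta\in\ker h$ fixes no vertex. If not, then $\ker h$ fixes a vertex or fixes exactly one end of $\mathcal T$ \cite{Tits}. In the first case $\ker h$ equals a vertex stabilizer and so is finitely generated. It is non-trivial because $\pi$ is not free. But the quotient of $\pi$ by a non-trivial finitely generated normal subgroup is finite or virtually cyclic \cite[Ch.~11]{Hempel}, and $\Gamma$ is neither. In the second case $\pi$ fixes the same end, because $\ker h$ is normal. Then every commutator in $\pi$ fixes a vertex, so $\Gamma$ is abelian, which is again false. This proves the claim.

The element $\beta$ translates along an axis. Let $e,e'$ be adjacent edges of the axis, oriented away from their common vertex. Finitely generated subgroups of $\pi$ are separable by the theorem of Agol \cite{Agol}. Applying this to the stabilizer of $e$, we find a finite index normal subgroup of $\pi$ that has no element taking $e$ to $e'$. There are finitely many pairs $e,e'$ modulo $\beta$, so a single finite index normal subgroup $\pi_0$ works for all of them. The axis then projects to a path without backtracking in the graph $\mathcal T/\pi_0$.

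Let $F_0=\pi_1(\mathcal T/\pi_0)$. The kernel of the natural surjection $\pi_0\to F_0$ is generated by vertex stabilizers, so $h|_{\pi_0}$ factors through $F_0$. In particular $F_0$ is non-abelian. A positive power of $\beta$ that lies in $\pi_0$ is non-trivial in $F_0$ and trivial in $\Gamma$. So the kernel of $F_0\to\Gamma$ is a non-trivial normal subgroup of $F_0$, and it contains a free group $H$ of rank $n$. By M.~Hall's theorem \cite{Hall}, $H$ is a free factor of a finite index subgroup $F'\subset F_0$. Let $\pi'$ be the preimage of $F'$ in $\pi_0$.
\end{proof}

\begin{proposition}\label{p:dense}
For every $d$ there is a finite cover $M_d$ of $M$ such that every dense subgroup $\Delta\subset\PSL$ generated by $d$ elements is the holonomy group of a projective structure on $M_d$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{l:spare} with $n=15+d$. Let $M_d$ be the cover corresponding to $\pi'$, and let $\rho:F'\to\Gamma$ be the induced homomorphism. By Theorem \ref{t:ET} there is an open neighborhood $U$ of the identity with the following property: any $\rho':F'\to\PSL$ with $\rho'(f)\in U\rho(f)$ for each basis element $f$ gives the holonomy of a projective structure on $M_d$. By \cite[Thm 2.1]{BG} we can shrink $U$ so that any elements of $U$ whose logarithms generate $\mathfrak{sl}_4(\R)$ generate a dense subgroup.

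Let $\delta_1,\dots,\delta_d$ generate $\Delta$. Choose $x_1,\dots,x_{15}\in\Delta\cap U$ whose logarithms form a basis of $\mathfrak{sl}_4(\R)$. They generate a dense subgroup $\Delta_0\subset\Delta$, so we can choose $y_i\in\Delta_0\delta_i\cap U$ for $i=1,\dots,d$. Let $\rho'$ send the $15+d$ basis elements provided by Lemma \ref{l:spare} to the $x_i$ and the $y_i$. Let it send each remaining basis element $f$ to a point of $\Delta\cap U\rho(f)$. The image of $\rho'$ is contained in $\Delta$ and contains every $\delta_i$, so it equals $\Delta$.
\end{proof}

\section{Examples}\label{s:examples}

It remains to find admissible polygons. We start with the one behind Remark \ref{r:explicit}.

\subsection{A Quadrilateral}

Let $R\in\SL$ be as in Remark \ref{r:explicit}, so that $R^4=-I$. Take $k=4$ and
$$(v_1^0,v_2^0,v_3^0,v_4^0)=(e_1,\ e_2,\ e_2+2e_3+e_4,\ -e_3),\qquad v_i^s=R^sv_i^0\quad(s=1,2,3).$$
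With $e_{ij}=e_i\wedge e_j$, the sides $\ell_0,\dots,\ell_3$ are $e_{12},e_{23},e_{34},e_{14}$, and
\begin{align*}
m_0&=e_{12}+2e_{13}+e_{14}, & m_1&=e_{23}+2e_{24}+e_{12},\\
m_2&=e_{34}+2e_{13}+e_{23}, & m_3&=e_{14}+2e_{24}+e_{34}.
\end{align*}
Since $R$ permutes the indices cyclically, it is enough to compute the pairings with $\ell_0$ and $m_0$:
$$
\begin{array}{c|rrrrrr}
\nu&\ell_1&m_1&\ell_2&m_2&\ell_3&m_3\\ \hline
\pair{\ell_0}{\nu}&0&0&1&1&0&1\\
\pair{m_0}{\nu}&1&-3&1&2&0&-3
\end{array}
$$
The zeros are exactly those allowed by (P1). The ratios $\tau_0(\nu)$ are $1$, $2$, and $-3$, so (P2) holds. Here $g_s=R^sgR^{-s}$, and $\Gamma$ is freely generated by $g_0g_1$, $g_0g_2$, and $g_0g_3$. Propositions \ref{p:interlaced} and \ref{p:hyperbolic} show that $\Omega/\Gamma$ is a closed hyperbolic manifold for all large $T$.

\subsection{Polygons With a Rotational Symmetry}

To distinguish commensurability classes we use symmetries of large order. Let $n$ be an odd prime. Let $R_n\in\SL$ rotate the plane $\langle e_1,e_2\rangle$ by $2\pi/n$ and fix $e_3$ and $e_4$.

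\begin{lemma}\label{l:symmetric}
There is an admissible polygon with $k=3n$ such that $p_{s+3}=R_np_s$ and $q_{s+3}=R_nq_s$ for all $s$.
\end{lemma}

\begin{proof}
We regard $p_s$ and $q_s$ as vectors. They are determined by the six free vectors $p_0,p_1,p_2,q_0,q_1,q_2$.

We claim that any four of the $2k$ vectors, no three of which belong to the same $R_n$-orbit, are independent for a generic choice of the free vectors. It suffices to show that their determinant is not the zero polynomial. The most constrained case is that of $x,R_n^ix,y,R_n^jy$ with $i,j\not\equiv0\pmod n$, and the other cases specialize to this one. The maps $R_n^i-I$ and $R_n^j-I$ are invertible on $\langle e_1,e_2\rangle$. So we can choose $x\in e_3+\langle e_1,e_2\rangle$ and $y\in e_4+\langle e_1,e_2\rangle$ with $R_n^ix-x=e_1$ and $R_n^jy-y=e_2$. The four vectors then span $\R^4$, which proves the claim.

Each of the lines $\ell_s,m_s$ is spanned by vectors from two different orbits. By the claim, (P1) therefore holds for an open dense set of choices. The same is true of the condition that $p_s,p_{s+2},p_{s+3},p_{s+4}$ be independent for all $s$. Fix $p_0,p_1,p_2$ from a choice satisfying both conditions. Then the linear functionals
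$$q\mapsto\pair{p_s\wedge q}{\ell_{s+2}}\quad\text{and}\quad q\mapsto\pair{p_s\wedge q}{\ell_{s+3}}$$
are independent. So for $s=0,1,2$ we can choose $q_s$ such that $\tau_s(\ell_{s+2})$ and $\tau_s(\ell_{s+3})$ have opposite signs. By symmetry (P2) then holds for every $s$. These sign conditions are open, so a small perturbation of the free vectors satisfies both (P1) and (P2).
\end{proof}

We are now ready to prove the results from the introduction.

\begin{proof}[Proof of Theorem \ref{t:main}]
For an odd prime $n$ take the polygon of Lemma \ref{l:symmetric}, with bases satisfying $v_i^{s+3}=R_nv_i^s$. Let $\Gamma$ be the group from Section \ref{s:polygons}. By Propositions \ref{p:interlaced} and \ref{p:hyperbolic}, $M=\Omega/\Gamma$ is a closed orientable hyperbolic manifold. Its fundamental group is not free, so the holonomy $h:\pi_1(M)\to\Gamma$ is not injective. The projective structure is therefore not convex.

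We have $R_ng_sR_n^{-1}=g_{s+3}$. So $R_n$ normalizes $\Gamma$, sends the limit lines in $C_s$ to those in $C_{s+3}$, and induces a diffeomorphism of $M$. The line through $[e_3]$ and $[e_4]$ is fixed pointwise by $R_n$, and so it is not a limit line. The components of $\RP^3\smallsetminus\Omega$ are the limit lines, so this line meets $\Omega$. Hence the diffeomorphism has a fixed point $z\in M$.

Let $\phi$ be the induced automorphism of $\pi_1(M,z)$. Then $\phi^n=1$, and $\phi\neq1$ because it descends to conjugation by $R_n$ on $\Gamma$. By Mostow rigidity $\phi$ is conjugation by an isometry of $\HH^3$ that normalizes $\pi_1(M)$. This isometry has odd order $n$, so it is a rotation. Together with $\pi_1(M)$ it generates a lattice commensurable with $\pi_1(M)$.

It follows that the invariant trace field of $M$ contains $\cos(2\pi/n)$, and so has degree at least $(n-1)/2$. The invariant trace field is a number field and a commensurability invariant \cite[Ch.~3]{MR}. Letting $n\to\infty$ therefore produces infinitely many commensurability classes.
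\end{proof}

\begin{proof}[Proof of Corollary \ref{c:space}]
By \cite{Koszul,Benoist} the holonomies of properly convex structures form an open and closed subset of $\mathrm{Hom}(\pi_1(M),\PGL)$. This subset is invariant under conjugation and consists of injective homomorphisms, so it does not contain $h$. The conjugacy class of the holonomy depends continuously on the structure. Hence the component of $\RP(M)$ containing $\Omega/\Gamma$ is disjoint from $\B(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dense}]
The group $\Gamma$ is torsion-free and so embeds in $\PSL$. Proposition \ref{p:dense} then gives the first assertion.

Suppose that the holonomy group is dense. The complement of the developing image is a proper closed invariant subset of $\RP^3$. Every orbit is dense, so this subset is empty. Finally, every connected covering space of $\RP^3$ is compact, whereas the universal cover of $M_d$ is not. Thus the developing map is not a covering map.
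\end{proof}

\end{document}
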